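\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\E}{\mathbb{E}\,}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{\bf Normal Approximation for the Empirical Kantorovich Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $W_n$ be the Kantorovich ($1$-Wasserstein) distance between a probability
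measure and the empirical measure of $n$ independent points drawn from it. We
prove that $W_n$ is asymptotically normal, with a polynomial rate, whenever
the measure has a density bounded away from zero and infinity on a convex body
or flat torus of dimension $d\ge5$. For uniform points on the torus, the
variance is asymptotic to a positive multiple of $n^{-1-2/d}$. We show that
the transport cost is stabilizing, by a deterministic estimate of the response
of the Kantorovich potential to the insertion of a point, and then apply
Stein's method for dependency graphs.
\end{abstract}

\section{Introduction}

A functional of a random point set is {\em stabilizing} if the effect of one
point can be read off from the configuration near that point. Penrose and
Yukich \cite{PY}, building on Avram and Bertsimas \cite{AB}, showed how to
turn a quantitative form of this property into a normal approximation. One
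cuts space into cubes, replaces the contribution of each cube by a version
depending only on nearby cubes, and applies Stein's method to the resulting
dependency graph. In their examples, such as proximity graphs and sequential
packing, locality comes from the rule defining the functional. Here we apply
their scheme to optimal transport, which has no such rule: a single new point
alters the optimal plan throughout the domain.

Let $\mu_n$ be the empirical measure of $n$ independent points with common law
$\mu$, and let $W_n$ be the Kantorovich distance from $\mu_n$ to $\mu$. For
absolutely continuous, compactly supported $\mu$ on $\R^d$ with $d\ge3$, the
mean of $W_n$ is of order $n^{-1/d}$; see Dudley \cite{Du} and Dobri\'c and
Yukich \cite{DY}. Much less is known about its fluctuations. For $d=1$ there
is a non-Gaussian limit law \cite{BGM}. In general, bounded differences give
$\Var W_n=O(1/n)$, and concentration estimates for related matching problems
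appear in \cite{DMT}. There are central limit theorems at scale $n^{-1/2}$ for
transport costs from $\mu_n$ to a measure {\em other than} $\mu$
\cite{BL,BGL}, but the limiting variance vanishes when the two measures
coincide; see the survey \cite{BGLR}. The closest work to ours is that of Feng
\cite{Fe}, on the fluctuations of the {\em quadratic} matching cost on the
flat torus for $d\ge5$ (a companion paper treats $d=2,3,4$). We know of no
nondegenerate limit law for $W_n$ itself for any absolutely continuous $\mu$
in dimension $d\ge3$.

We obtain one in every dimension $d\ge5$, and the result has three features.
First, it concerns the distance cost, which is neither smooth nor strictly
convex. Second, it allows a boundary and a non-uniform density, which need not
even be continuous. Third, it comes with a polynomial error bound. For uniform
points on the torus we also show that the rescaled variance has a positive
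limit.

It may help to say which parts of the method are borrowed. The passage from
stabilization to a dependency graph is that of \cite{AB,PY}, with the bound of
Chen and Shao \cite{CS}. The idea of stabilizing the add-one cost, rather than
a score attached to each point, goes back to \cite{KL,PY1}; quantitative
versions that need no radius of stabilization are in \cite{ChSe,LPY}. That the
potential should respond to a new point like a Green function is suggested by
the linearization heuristic of \cite{CLPS}. Strong concavity of the dual
functional, and its study by entropic smoothing, are familiar from the
stability theory of optimal transport \cite{DM,KLM}, and our iteration over
level sets is Stampacchia's \cite{St}. The new ingredient is a Sobolev-type
form of strong concavity for the distance cost (Lemma \ref{key}). It needs no
information on the shapes of the transport cells or the lengths of the
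transport rays.

\section{General results}

Let $K$ be either a convex body in $\R^d$ (compact, with non-empty interior)
or the flat torus $\R^d/\Z^d$. In both cases $|x-y|$ is the geodesic distance.
Let $\mu$ be a probability measure on $K$ with Borel density $\kappa$
satisfying
\begin{equation}\label{dens}
0<\inf_K\kappa\le\sup_K\kappa<\infty .
\end{equation}
By Kantorovich--Rubinstein duality,
$$
W_n=\sup\Big\{\int h\,d\mu_n-\int h\,d\mu:\ h\text{ is $1$-Lipschitz on }K\Big\}.
$$

We rescale so that the points have spacing of order one. Put $L:=n^{1/d}$ and
$\Omega:=LK$, and let $\nu(dy):=\kappa(y/L)\,dy$, a measure of mass $n$ on
$\Omega$. For finite $\X\subset\Omega$ define
\begin{equation}\label{Fdef}
F(\X):=\sup\Big\{\sum_{x\in\X}h(x):\ h\text{ is $1$-Lipschitz on }\Omega,\
\int h\,d\nu=0\Big\}.
\end{equation}
Let $X_1,X_2,\ldots$ be independent with law $\nu/n$, and set
$\X_k:=\{X_1,\ldots,X_k\}$. Then $F(\X_n)$ has the law of $nLW_n$.

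Let $\Po$ be a Poisson process on $\Omega$ with intensity $\nu$. In statements
about $\Po$ alone, $n$ need not be an integer. Write $\X^x:=\X\cup\{x\}$ and
$D_xF(\X):=F(\X^x)-F(\X)$, and let $B_r(x)$ be the closed ball in $\Omega$.
The {\em add-one cost} at $x$ and its localization are
$$
\Delta(x):=D_xF(\Po),\qquad
\Delta_R(x):=\E[\Delta(x)\mid\Po\cap B_R(x)].
$$

\begin{defn}
$F$ is {\em polynomially stabilizing in mean square} if there are $\theta>0$
and $C<\infty$ such that, for all large $n$ and all $1\le R\le L$,
\begin{equation}\label{stab}
\frac1n\int_\Omega\E[(\Delta(x)-\Delta_R(x))^2]\,\nu(dx)
\le C(\log n)^CR^{-\theta}.
\end{equation}
\end{defn}

Let $\Phi$ be the standard normal distribution function. Our main result is
the following.

\begin{theo}\label{main}
Suppose $d\ge5$ and (\ref{dens}) holds. There are $\theta>0$, depending only
on $d$, and finite $C$ and $n_0$, depending on $K$ and $\kappa$, such that for
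$n\ge n_0$,
\begin{equation}\label{rate}
\sup_{t\in\R}\left|P\left[\frac{W_n-\E W_n}{(\Var W_n)^{1/2}}\le t\right]
-\Phi(t)\right|\le Cn^{-\theta}
\end{equation}
and
\begin{equation}\label{lower}
\Var W_n\ge n^{-1-2/d}(\log n)^{-C}.
\end{equation}
\end{theo}

In the homogeneous case we can identify the denominator in (\ref{rate}).

\begin{theo}\label{torus}
Suppose $d\ge5$, $K=\R^d/\Z^d$ and $\kappa\equiv1$. There are constants
$\sigma,\theta,C\in(0,\infty)$, depending only on $d$, such that
$$
\big|n^{1+2/d}\Var W_n-\sigma^2\big|\le Cn^{-\theta}.
$$
\end{theo}

\begin{coro}
For uniform points on the flat torus of dimension $d\ge5$, the variables
$n^{1/2+1/d}(W_n-\E W_n)$ converge in distribution to a centered normal
variable with variance $\sigma^2>0$.
\end{coro}

Theorem \ref{main} rests on the next result.

\begin{theo}\label{stabthm}
If $d\ge5$ and (\ref{dens}) holds, then $F$ is polynomially stabilizing in
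mean square, with $\theta$ depending only on $d$.
\end{theo}

\noindent{\bf Remarks}
\begin{enumerate}
\item The restriction on $d$ arises as follows. Inserting a point changes the
potential by a function which we bound in weak $L^{d/(d-2)}$, the space to
which the Green function $|y|^{2-d}$ belongs. We need a bound in $L^q$ for
some $q<2$, and $d/(d-2)<2$ exactly when $d\ge5$.

\item We have not optimized $\theta$. Outside the setting of Theorem
\ref{torus} we do not prove an upper bound matching (\ref{lower}), because we
do not control the spatial variation of $\E\Delta(x)$. The proof of
(\ref{rate}) does not need such control.

\item We prove nothing about $d\le4$, about costs $|x-y|^p$ with $p\ne1$, or
about two independent samples of equal size.
\end{enumerate}

\section{Applications}

Throughout this section $d\ge5$.

\subsection{Optimal allocation in the cube}

Place $n$ independent uniform points in $[0,1]^d$ and divide the cube into $n$
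regions of equal volume, one for each point. Choose the division so as to
minimize the mean distance from a location to the point that serves it. The
minimum is $W_n$, so Theorem \ref{main} gives a central limit theorem for the
cost of the optimal allocation. The same holds in a ball or a convex polytope.

\subsection{Matching to a discrete reference measure}

In computations $\mu$ is replaced by a discrete measure $\mu'$. Suppose that
the Kantorovich distance from $\mu'$ to $\mu$ is at most $n^{-1/2-1/d-\ep}$
for some $\ep>0$. This can be arranged with a weighted grid of
$O(n^{1+d/2+d\ep})$ atoms. By the triangle inequality, (\ref{lower}) and
(\ref{perturb}) below, the distance from $\mu_n$ to $\mu'$ also satisfies
(\ref{rate}), with $\theta$ now depending on $\ep$.

\subsection{Goodness of fit}

Consider the test that rejects the hypothesis $\mu$ when $W_n$ exceeds its
null mean by $z$ null standard deviations. By Theorem \ref{main}, its level is
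$1-\Phi(z)+O(n^{-\theta})$. Thus two moments suffice to calibrate the test
asymptotically.

\section{Proof of Theorems}

From now on $d\ge5$ and $n$ is large. Positive constants $c,C$ may depend on
$K$ and $\kappa$, while $\theta>0$ depends only on $d$. The symbol $\Lambda$
stands for a quantity of the form $C(\log n)^C$. All four may change from line
to line.

\subsection{A CLT for dependency graphs}

A graph on an index set is a {\em dependency graph} for variables $(Y_i)$ if
any two disjoint sets of indices with no edge between them index independent
families. For a random variable $Z$ of finite positive variance, let $d_K(Z)$
be the left side of (\ref{rate}) with $Z$ in place of $W_n$.

\begin{lemm}[Chen and Shao {\cite[Theorems 2.4 and 2.7]{CS}}]\label{chenshao}
Let $(Y_i)$ be finitely many centered variables having a dependency graph of
maximal degree at most $D$, and let $Y=\sum_iY_i$ have positive variance. Then
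$d_K(Y)\le C(D)(\Var Y)^{-3/2}\sum_i\E|Y_i|^3$.
\end{lemm}

Suppose $\Var(Z-Z')\le\ep^2\Var Z$ with $\ep\le1/2$. Then the standardized
versions of $Z$ and $Z'$ differ by $O(\ep)$ in $L^2$, and Chebyshev's
inequality gives
\begin{equation}\label{perturb}
\big|(\Var Z'/\Var Z)^{1/2}-1\big|\le\ep,\qquad
|d_K(Z')-d_K(Z)|\le C\ep^{2/3}.
\end{equation}
We also use the Poincar\'e inequality and the Mecke formula \cite{LP}:
$$
\Var H(\Po)\le\int\E[(D_xH(\Po))^2]\,\nu(dx),\qquad
\E\sum_{x\in\Po}H(x,\Po)=\int\E H(x,\Po^x)\,\nu(dx).
$$
The first holds for square integrable $H$, and the second whenever either side
converges absolutely.

\subsection{Auxiliary lemmas}

The lemmas in this subsection are deterministic. We write $\|\cdot\|_p$ for
Lebesgue norms on $\Omega$, and $\langle h\rangle$ for the Lebesgue mean of
$h$. By (\ref{dens}), $\nu$ is comparable to Lebesgue measure. A ball of
radius $r\le\operatorname{diam}\Omega$ has measure between $cr^d$ and $Cr^d$.
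For Lipschitz $h$ and $x\in\Omega$,
\begin{equation}\label{sob}
\|h-\langle h\rangle\|_{d/(d-1)}\le C\|\nabla h\|_1,\qquad
\int_{B_1(x)}\frac{|h(y)|}{|y-x|}\,dy\le C\int_{B_2(x)}(|\nabla h|+|h|).
\end{equation}
The first inequality is the scale invariant Sobolev--Poincar\'e inequality.
For the second, note that $B_2(x)$ is convex and contains a Euclidean ball of
radius $c$; extend $h$ from it to $W^{1,1}(\R^d)$ and use Hardy's inequality.

For non-empty finite $\X$ put $\rho_\X:=\#\X/n$ and
$$
J_\X(h):=\sum_{x\in\X}h(x)-\rho_\X\int h\,d\nu .
$$
This functional is linear and vanishes on constants, and $F(\X)$ is its
maximum over $1$-Lipschitz $h$. Let $f_\X$ be a maximizer with
$\int f_\X\,d\nu=0$. We call it the {\em potential} of $\X$; its uniqueness is
shown below. Put $f_\emptyset:=0$. Using each of $f_\X$ and $f_{\X^x}$ as a
competitor for the other gives
\begin{equation}\label{sandwich}
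f_\X(x)\le D_xF(\X)\le f_{\X^x}(x).
\end{equation}
In particular, potentials and add-one costs are bounded by $CL$.

For finite $\Y\subset\Omega$ and $a:\Y\to\R$, let
$$
g_a(y):=\max_{z\in\Y}\,(a(z)-|y-z|).
$$
For almost every $y$ the maximum is attained at a unique point
$\tau_a(y)\in\Y$, since ties lie on countably many hyperboloids, hyperplanes
or rays. Hence the convex function $a\mapsto\int g_a\,d\nu$ is differentiable,
with partial derivatives $\nu\{\tau_a=z\}$.

Suppose $\Y\supset\X$ and $a$ is the restriction of $f_\X$ to $\Y$. Then
$g_a\le f_\X$, with equality on $\Y$, so optimality forces $g_a=f_\X$. Also,
for any $b:\Y\to\R$ we have
$\sum_\X b-\rho_\X\int g_b\,d\nu\le J_\X(g_b)\le F(\X)$, with equality at
$b=a$. Differentiating at $a$ gives
\begin{equation}\label{cells}
\nu\{\tau_a=z\}=\rho_\X^{-1}\mathbf 1\{z\in\X\},\qquad z\in\Y.
\end{equation}

For any $a,u:\Y\to\R$, the function $t\mapsto g_{a+tu}(y)$ is convex, with
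slope $u(\tau_{a+tu}(y))$. This slope is therefore nondecreasing in $t$, and
\begin{equation}\label{slopes}
u\circ\tau_a\le g_{a+u}-g_a=\int_0^1u\circ\tau_{a+tu}\,dt\le u\circ\tau_{a+u}
\quad\text{a.e.}
\end{equation}

\begin{lemm}\label{key}
Let $\Y$ be non-empty, with at most $N$ points in any unit ball. Let
$a,u:\Y\to\R$, and let $T:\R\to\R$ be nondecreasing and $1$-Lipschitz. Put
$$
w_t:=T\circ u\circ\tau_{a+tu},\qquad\En:=\int(w_1-w_0)\,d\nu .
$$
Then for all $\lambda\ge1$,
\begin{equation}\label{key1}
\int_0^1\|w_t^2-\langle w_t^2\rangle\|_{d/(d-1)}\,dt
\le CN\lambda\En+\lambda^{-1}\int_0^1\|w_t\|_2^2\,dt .
\end{equation}
On the torus we also have, for every vector $v$,
\begin{equation}\label{key2}
\int_0^1\|w_t(\cdot+v)-w_t\|_1\,dt\le C|v|(Nn\En)^{1/2}.
\end{equation}
\end{lemm}

\begin{proof}
Fix $\ep>0$. For each $t$ and $y$, let $\pi$ be the probability measure on
$\Y$ with weights proportional to
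$$
\exp\big((a(z)+tu(z)-|y-z|)/\ep\big).
$$
On the torus, lift to $\R^d$ and let $z$ range over all lifts of the points of
$\Y$, with Euclidean distance. Put $e(z):=(z-y)/|z-y|$ and define the following
functions of $(t,y)$:
$$
w:=\mathbb{E}_\pi T(u),\qquad b:=\mathbb{E}_\pi e,\qquad
S:=\ep^{-1}\mathbb{E}_\pi|e-b|^2 .
$$
Differentiation gives
\begin{align*}
\partial_tw&=\ep^{-1}\Cov_\pi(T(u),u)\ge\ep^{-1}\Var_\pi T(u),\\
\nabla w&=\ep^{-1}\Cov_\pi(T(u),e),\\
\operatorname{div}b&=S-(d-1)\mathbb{E}_\pi|z-y|^{-1}.
\end{align*}
The inequality holds because $(T(s)-T(s'))(s-s')\ge(T(s)-T(s'))^2$. By the
Cauchy--Schwarz inequality,
\begin{equation}\label{pointwise}
|\nabla w|^2\le S\,\partial_tw,\qquad
S\le\operatorname{div}b+\frac{d-1}{\dist(y,\Y)} .
\end{equation}
The function $w$ is Lipschitz in $y$. The field $b$ lies in $W^{1,1}$ and
satisfies $|b|\le1$. If $\Omega$ is a convex body, then $b$ has non-positive
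outward normal component on $\partial\Omega$, since each $e(z)$ does.

Fix $t$, and write $I:=\|\nabla(w^2)\|_1$ and $A:=\int\partial_tw\,d\nu$.
Integration by parts gives $\int w^2\operatorname{div}b\le I$. Summing the
second inequality of (\ref{sob}) over $\Y$ gives
$$
\int\frac{w^2}{\dist(\cdot,\Y)}\le CN(I+\|w\|_2^2).
$$
So by (\ref{pointwise}),
$$
I^2\le4\int\partial_tw\int w^2S\le CNA\,(I+\|w\|_2^2).
$$
By the arithmetic--geometric mean inequality, for any fixed $c>0$ we have
$I\le CN\lambda A+c\lambda^{-1}\|w\|_2^2$. Now apply the first inequality of
(\ref{sob}) to $w^2$ and integrate over $t$. The integral of $A$ is the
difference between the values of $\int w\,d\nu$ at $t=1$ and $t=0$. As
$\ep\downarrow0$ we have $w\to w_t$ boundedly and almost everywhere, for each
$t$, and (\ref{key1}) follows.

On the torus, (\ref{pointwise}) gives $\int S\le CNn$ and hence
$\|\nabla w\|_1\le C(NnA)^{1/2}$. Integrating over $t$ and letting
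$\ep\downarrow0$ yields (\ref{key2}).
\end{proof}

Lemma \ref{key} implies that the potential is unique. Indeed, let $a$ and
$a+u$ be the restrictions to $\X$ of two potentials, and take
$T(s)=s-\min u$. By (\ref{cells}), $\En=0$, so $w_t=w_0$ almost everywhere for
all $t$. Letting $\lambda\to\infty$ in (\ref{key1}) shows that $w_0$ is
constant. Thus $u$ is constant, and the two normalized potentials agree.

From now on
$$
N:=\log n,\qquad\gamma:=\frac d{d-2}\le\frac53,\qquad q:=\frac95 .
$$
Call $\X$ {\em regular} if $n/2\le\#\X\le2n$ and no unit ball contains more
than $N$ points of $\X$.

\begin{lemm}\label{response}
Let $\X$ be regular, let $x\notin\X$, and put $u:=f_{\X^x}-f_\X$. Then
\begin{equation}\label{Lq}
\|u\|_q+\|u\|_2+\|u\|_\infty\le CN
\end{equation}
and
\begin{equation}\label{decay}
|u(y)|\le CN^2(1+|y-x|)^{-1/(d+1)},\qquad y\in\Omega .
\end{equation}
\end{lemm}

\begin{proof}
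Take $\Y=\X^x$, let $a$ be the restriction of $f_\X$ to $\Y$, and write
$\tau_t:=\tau_{a+tu}$. By (\ref{cells}), the image of $\nu$ under $\tau_0$
gives mass $n/\#\X$ to each point of $\X$. Its image under $\tau_1$ gives mass
$n/(\#\X+1)\in[1/3,2]$ to each point of $\Y$. So the two images differ by at
most $2$ on any subset of $\Y$.

Let $s$ be a median of $u\circ\tau_0$ under $\nu$. For $k>0$ put
$$
V_+(k):=2+\nu\{u\circ\tau_0>s+k\},\qquad
V_-(k):=2+\nu\{u\circ\tau_1<s-k\}.
$$
By (\ref{slopes}), $\nu\{\pm(u-s)>k\}\le V_\pm(k)$.

{\em Step 1: a recursion.} Apply Lemma \ref{key} with
$T(v)=\min((v-s-k)_+,k)$, and call the resulting energy $\En_+$. Then
$\En_+\le2k$. Each $w_t$ vanishes outside $\{u\circ\tau_1>s+k\}$, a set of
$\nu$-measure at most $V_+(k)\le n/2+2$. In particular $w_t$ vanishes on a
fixed proportion of $\Omega$. By H\"older's inequality,
$$
\|w_t\|_2^2\le CV_+(k)^{1/d}\|w_t^2\|_{d/(d-1)}
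\le C_0V_+(k)^{1/d}\|w_t^2-\langle w_t^2\rangle\|_{d/(d-1)} .
$$
Take $\lambda=2C_0V_+(k)^{1/d}$ in (\ref{key1}), and note that $w_t=k$ on
$\{u\circ\tau_0>s+2k\}$. This gives the case with the plus sign of
\begin{equation}\label{rec}
k^2\,(V_\pm(2k)-2)\le CN\,V_\pm(k)^{2/d}\,\En_\pm .
\end{equation}
For the minus sign, run the same argument with $(a+u,-u)$ in place of $(a,u)$
and $T(v)=\min((v+s-k)_+,k)$. Now $w_t$ vanishes outside
$\{u\circ\tau_0<s-k\}$, whose $\nu$-measure is at most $\min(V_-(k),n/2)$.
Again $\En_-\le2k$. Moreover, in passing from $\tau_0$ to $\tau_1$ each point
of $\X$ loses only the fraction $1/(\#\X+1)$ of its mass, so
\begin{equation}\label{Eminus}
\En_-\le2kV_-(k)/n .
\end{equation}

{\em Step 2: proof of (\ref{Lq}).} For $k\le N$, (\ref{rec}) gives
$V_\pm(2k)\le C(N/k)V_\pm(k)^{2/d}$. Since $\gamma-1=2\gamma/d$, the finite
quantity $M:=\sup_{0<k\le N}(k/N)^\gamma V_\pm(k)$ satisfies $M\le CM^{2/d}$.
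Thus
\begin{equation}\label{weak}
\nu\{\pm(u-s)>k\}\le V_\pm(k)\le C(N/k)^\gamma,\qquad0<k\le N .
\end{equation}
As $u$ is $2$-Lipschitz, the case $k=N$ gives $\|u-s\|_\infty\le N+C$.
Integrating (\ref{weak}) gives $\|u-s\|_q\le CN$ and
$\|u-s\|_1\le CNn^{1-1/\gamma}$. Since $\int u\,d\nu=0$, we have
$|s|\le CNn^{-1/\gamma}\le CN/L$. As $q>\gamma$, (\ref{Lq}) follows.

{\em Step 3: the lower bound in (\ref{decay}).} By (\ref{rec}),
(\ref{Eminus}) and (\ref{weak}), $V_-(2k)-2\le C(N/k)^{2\gamma}/n$. At $k=N/L$
the right side is $CL^{2\gamma-d}$, which is less than $1/3$. Every point of
$\Y$ has mass at least $1/3$ under $\tau_1$, so $u\ge s-2N/L$ on $\Y$. By
(\ref{slopes}), $u\ge-CN/L$ on all of $\Omega$.

{\em Step 4: the upper bound in (\ref{decay}).} Let $U$ be a connected
component of $\{u>h\}$, where $h\in\R$, and let $\varphi:=(u-h)\mathbf 1_U$.
The functions $f_\X+\varphi$ and $f_{\X^x}-\varphi$ are $1$-Lipschitz, since
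each is obtained by joining two such functions continuously along $\partial U$.
Optimality gives $J_\X(\varphi)\le0\le J_{\X^x}(\varphi)$. Subtracting, we
find $\varphi(x)\ge n^{-1}\int\varphi\,d\nu>0$, so $x\in U$. Hence every
non-empty set $\{u>h\}$ is connected and contains $x$.

Suppose $u(y)>s+2k$ with $k\le1$. The set $\{u>s+2k\}$ then has points at all
distances up to $|y-x|$ from $x$, and its $(k/2)$-neighborhood lies in
$\{u>s+k\}$. So by (\ref{weak}), $c|y-x|k^{d-1}\le C(N/k)^\gamma$, and
therefore $|y-x|\le CN^2k^{-(d+1)}$. This proves the upper bound in
(\ref{decay}) when $|y-x|\ge CN^2$. For smaller distances it follows from
$\|u\|_\infty\le CN$.
\end{proof}

By (\ref{sandwich}) and (\ref{Lq}), for regular $\X$,
\begin{equation}\label{close}
|D_xF(\X)-f_\X(x)|\le CN .
\end{equation}
The next lemma shows that the add-one cost is nearly determined by the points
and the potential near $x$.

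\begin{lemm}\label{local}
Let $\X$ and $\X'$ be regular sets not containing $x$, and suppose that they
agree in $B_r(x)$, where $r\ge1$. Put
$I:=\int_{B_{r+1}(x)}(f_\X-f_{\X'})^2$. Then
\begin{multline}\label{localeq}
(D_xF(\X)-D_xF(\X'))^2\\
\le\Lambda r^{-2/(d+1)}
+\Lambda r^{2d}\big(I+I^{2/(d+2)}+(\rho_\X-\rho_{\X'})^2+n^{-2}\big).
\end{multline}
\end{lemm}

\begin{proof}
Write $f:=f_\X$, $f':=f_{\X'}$ and $\delta:=\sup_{B_r(x)}|f-f'|$. Since $f-f'$
is $2$-Lipschitz, $I\ge c\delta^2\min(\delta,1)^d$, so
$\delta^2\le C(I+I^{2/(d+2)})$.

Let $u:=f_{\X^x}-f$. By (\ref{decay}) we can choose
$h=CN^2r^{-1/(d+1)}$ so that $\varphi:=(u-h)_+$ vanishes at distance $r$ or
more from $x$. Also $0\le\varphi\le CN$. The functions
$f+\varphi=\max(f,f_{\X^x}-h)$ and $f+u-\varphi=\min(f_{\X^x},f+h)$ are
$1$-Lipschitz. In particular $J_\X(u-\varphi)\le0$, and so
$$
D_xF(\X)=J_\X(u)+f(x)+u(x)\le J_\X(\varphi)+f(x)+\varphi(x)+h .
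$$
Define $\varphi':=(f+\varphi-\delta-f')_+$ on $B_r(x)$, and $\varphi':=0$
elsewhere. Then $\varphi-2\delta\le\varphi'\le\varphi$, so $\varphi'$ is
continuous. On the ball, $f'+\varphi'=\max(f',f+\varphi-\delta)$. Hence
$f'+\varphi'$ is $1$-Lipschitz, and using it as a competitor gives
$$
D_xF(\X')\ge J_{\X'}(\varphi')+f'(x)+\varphi'(x)-n^{-1}\int\varphi'\,d\nu .
$$
The two sets have the same points in $B_r(x)$, at most $CNr^d$ in number.
Subtracting the last two displays,
$$
D_xF(\X)-D_xF(\X')\le h+CNr^d\big(\delta+|\rho_\X-\rho_{\X'}|+n^{-1}\big).
$$
Interchanging $\X$ and $\X'$ completes the proof.
\end{proof}

This proof compares the two problems only inside $B_{r+1}(x)$. It therefore
also applies when $\X$ and $\X'$ lie in two tori of different sizes, both with
Lebesgue measure, in which this ball is identified. In that case $n^{-2}$
refers to the smaller torus and $\Lambda$ to the larger.

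\subsection{Proof of Theorem \ref{stabthm}}

By Poisson and binomial tail bounds, the random sets considered below fail to
be regular with probability smaller than any power of $n$. Potentials and
add-one costs are always bounded by $CL$. Irregular sets thus contribute
negligibly to our estimates, and we discard them without further comment.

Write $f:=f_\Po$ and $u_z:=f_{\Po^z}-f$. By the Poincar\'e inequality and
(\ref{Lq}),
\begin{equation}\label{varf}
\int\Var f(y)\,dy\le\int\E\|u_z\|_2^2\,\nu(dz)\le\Lambda n,
\qquad\int\Var\Delta(x)\,\nu(dx)\le\Lambda n,
\end{equation}
where the second bound follows from the first and (\ref{close}). This proves
(\ref{stab}) for bounded $R$.

Now let $R$ be large and $1\le r\le R/2-1$. Given $x$, obtain $\Po'$ from
$\Po$ by resampling outside $B_R(x)$. Then
$$
\E(\Delta(x)-\Delta_R(x))^2=\tfrac12\E(D_xF(\Po)-D_xF(\Po'))^2 .
$$
Let $I_x$ be the integral in Lemma \ref{local} for this pair. For
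$y\in B_{r+1}(x)$, the Poincar\'e inequality applied outside $B_R(x)$ gives
$$
\E(f_\Po(y)-f_{\Po'}(y))^2\le2\int_{|z-y|>R/2}\E u_z(y)^2\,\nu(dz).
$$
By Lemma \ref{response}, since $2-q=1/5$,
$$
\int_{|y-z|>R/2}u_z(y)^2\,dy
\le\|u_z\|_q^q\sup_{|y-z|>R/2}|u_z(y)|^{1/5}\le\Lambda R^{-1/(5d+5)} .
$$
By Fubini's theorem, $n^{-1}\int\E I_x\,\nu(dx)\le\Lambda r^dR^{-1/(5d+5)}$.
Also $\E(\rho_\Po-\rho_{\Po'})^2\le2/n\le2R^{-d}$. Average (\ref{localeq})
over $x$ and the configurations, using Jensen's inequality for the term
$I^{2/(d+2)}$. Taking $r$ to be a sufficiently small power of $R$ gives
(\ref{stab}). \qed

\subsection{Proof of Theorem \ref{main}}

We subtract from $F$ the average effect of the number of points. Put
$$
\alpha(x):=\E\Delta(x),\quad\bar\alpha:=\frac1n\int\alpha\,d\nu,\quad
G(\X):=F(\X)-\bar\alpha\,\#\X,\quad v_n:=\Var G(\Po).
$$
We bound $v_n$ from below, prove normal approximation for $G(\Po)$, and then
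pass to $G(\X_n)$.

\begin{lemm}\label{varlow}
We have $v_n\ge\int(\alpha-\bar\alpha)^2\,d\nu$ and $v_n\ge n/\Lambda$.
\end{lemm}

\begin{proof}
By the Mecke formula, $\sum_{x\in\Po}(\alpha(x)-\bar\alpha)$ has variance
$\int(\alpha-\bar\alpha)^2d\nu$, and its covariance with $G(\Po)$ has the same
value. The Cauchy--Schwarz inequality gives the first assertion.

Let $\psi(s):=\min(s^2,|s|)$. We claim that
\begin{equation}\label{nondeg}
\int\E\psi(\Delta(x)-\bar\alpha)\,\nu(dx)\ge cn .
\end{equation}
Choose a constant $r_0$ such that all balls of radius $r_0$ have $\nu$-measure
greater than $2$, and put $r_1:=2r_0+5$. Suppose that
$\Po\cap B_{r_1}(x)=\emptyset$ and $\#\Po\ge n/2$. This event has probability
at least $c$.

Let $f^+:=f_{\Po^x}$. By (\ref{cells}), the set assigned to $x$ has measure at
most $2$. So there are $y\in B_{r_0}(x)$ and $x'\in\Po$ with
$f^+(y)=f^+(x')-|y-x'|$. Here $|y-x'|>r_0+5$. Let $z$ be the point at distance
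$r_0+4$ from $y$ on a geodesic to $x'$. Then
$f^+(z)=f^+(y)+r_0+4\ge f^+(x)+4$. By (\ref{sandwich}),
$$
D_{z'}F(\Po^x)\ge f^+(z')\ge\Delta(x)+3
\quad\text{for }z'\in B_1(z)\subset B_{r_1}(x).
$$
Thus either $|\Delta(x)-\bar\alpha|\ge1$, or
$D_{z'}F(\Po^x)-\bar\alpha\ge1$ throughout $B_1(z)$. Therefore
$$
c\le\E\psi(\Delta(x)-\bar\alpha)
+\E\Big[\mathbf 1\{\Po\cap B_{r_1}(x)=\emptyset\}
\int_{B_{r_1}(x)}\psi(D_{z'}F(\Po^x)-\bar\alpha)\,\nu(dz')\Big].
$$
Integrate over $x$. By the Mecke formula, the last term becomes an expected
sum over those points of $\Po$ with no other point within distance $r_1$. The
balls of radius $r_1$ about such points have bounded overlap, so this term is
at most $C$ times the left side of (\ref{nondeg}). The claim follows.

Since $\psi$ is $2$-Lipschitz, Theorem \ref{stabthm} lets us choose
$R=(\log n)^C$ so that (\ref{nondeg}) holds with $\Delta_R$ in place of
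$\Delta$. Let $\chi_x(\Po)$ be $\Delta_R(x)-\bar\alpha$ truncated to
$[-1,1]$, and put
$$
S:=\sum_{x\in\Po}\chi_x(\Po\setminus\{x\})-\int\chi_x(\Po)\,\nu(dx).
$$
By the Mecke formula, $\E S=0$ and
$$
\E[G(\Po)S]=\int\E[(\Delta(x)-\bar\alpha)\chi_x(\Po)]\,\nu(dx)
=\int\E\psi(\Delta_R(x)-\bar\alpha)\,\nu(dx)\ge cn .
$$
Since $\chi_x$ depends only on the points in $B_R(x)$, we have
$|D_zS|\le1+2\#(\Po\cap B_R(z))+2\nu(B_R(z))$. The Poincar\'e inequality gives
$\Var S\le CnR^{2d}$. Hence $v_n\ge cnR^{-2d}$, by the Cauchy--Schwarz
inequality.
\end{proof}

\begin{lemm}\label{poisclt}
We have $d_K(G(\Po))\le Cn^{-\theta}$.
\end{lemm}

\begin{proof}
Choose $R\in[L^{1/d},2L^{1/d}]$ with $L/R$ an integer. Cover $\Omega$ by cubes
of a grid of side $R$, and order these cubes. For a cube $Q$, let $\F_{<Q}$
and $\F_{\le Q}$ be generated by the points in the earlier cubes, without and
with $Q$ respectively. Let $\G_Q$ be generated by the points in $Q$ and the
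cubes touching it. Define
$$
\xi_Q:=\E[G(\Po)\mid\F_{\le Q}]-\E[G(\Po)\mid\F_{<Q}],\qquad
Y_Q:=\E[\xi_Q\mid\G_Q],\qquad Y:=\sum_QY_Q .
$$
The variables $Y_Q$ have a dependency graph of degree less than $5^d$.

Conditional expectations with respect to the points in different regions
commute. Hence $(Y_Q)$, like $(\xi_Q)$, is a martingale difference sequence.
Moreover, for $x\in Q$,
$$
D_x(\xi_Q-Y_Q)=\E\big[\Delta(x)-\E[\Delta(x)\mid\G_Q]\ \big|\ \F_{\le Q}\big].
$$
The $\sigma$-field $\G_Q$ contains that generated by $\Po\cap B_R(x)$. Apply
the Poincar\'e inequality to the points in $Q$, given all the others, and sum
over $Q$. By Theorem \ref{stabthm} and Lemma \ref{varlow},
\begin{equation}\label{remainder}
\Var(G(\Po)-Y)=\sum_Q\E(\xi_Q-Y_Q)^2\le\Lambda nR^{-\theta}\le Cn^{-\theta}v_n .
\end{equation}

Each point changes $G$ by at most $CL$, so
$|Y_Q|\le CL(\#(\Po\cap Q)+R^d)$. Thus $|Y_Q|\le CLR^d$ outside an event of
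probability $\exp(-cR^d)$. Also $\sum_Q\E Y_Q^2\le\sum_Q\E\xi_Q^2=v_n$. So
$\sum_Q\E|Y_Q|^3\le CLR^dv_n$, and Lemma \ref{chenshao} gives
$$
d_K(Y)\le CLR^dv_n^{-1/2}\le\Lambda L^{2-d/2}\le\Lambda L^{-1/2}.
$$
Now use (\ref{remainder}) and (\ref{perturb}).
\end{proof}

Realize $\Po$ as $\X_M$, where $M$ is Poisson with mean $n$ and independent of
$(X_i)$.

\begin{lemm}\label{depois}
We have $\E(G(\X_M)-G(\X_n))^2\le Cn^{-\theta}v_n$.
\end{lemm}

\begin{proof}
The event $|M-n|>\sqrt n\log n$ contributes negligibly. Put
$m:=\lfloor n-\sqrt n\log n\rfloor$, and let $M^*$ be a further independent
Poisson variable with mean $n$. Form a copy $\Po^*$ of $\Po$ from
$\X_{\min(m,M^*)}$ and $(M^*-m)_+$ new independent points. Then $\Po^*$ is
independent of $M,X_{m+1},X_{m+2},\ldots$. For $m\le k\le n+\sqrt n\log n$,
put
$$
\zeta_k:=D_{X_{k+1}}F(\X_k)-\bar\alpha,\qquad
\zeta_k^*:=D_{X_{k+1}}F(\Po^*)-\bar\alpha .
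$$
Up to sign, $G(\X_M)-G(\X_n)$ is a sum of $|M-n|$ of the $\zeta_k$.

We first show that, uniformly in $k$,
\begin{equation}\label{zeta}
\E(\zeta_k-\zeta_k^*)^2\le Cn^{-\theta}.
\end{equation}
Outside a negligible event, $\X_k$ is obtained from $\Po^*$ by at most
$\Lambda\sqrt n$ deletions and insertions, passing only through regular sets.
By (\ref{Lq}), the function $U:=f_{\X_k}-f_{\Po^*}$ has
$\|U\|_q\le\Lambda\sqrt n$. It is $2$-Lipschitz, so
$\|U\|_\infty^{q+d}\le C\|U\|_q^q$. Hence
$$
\|U\|_2^2\le\|U\|_\infty^{2-q}\|U\|_q^q
\le C\|U\|_q^{q(d+2)/(q+d)}\le Cn^{1-\theta},
$$
because $q<2$ implies $q(d+2)/(q+d)<2$.

Now average over the independent point $x=X_{k+1}$. The set of $x$ for which
the two configurations differ in $B_r(x)$ has measure at most
$\Lambda\sqrt n\,r^d$. There, by (\ref{close}), the add-one costs differ by at
most $|U(x)|+CN$. For other $x$ use Lemma \ref{local}. The average of $I$ is
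at most $Cr^dn^{-\theta}$, and the values of $\rho$ differ by at most
$\Lambda n^{-1/2}$. Taking $r$ to be a small power of $n$ proves
(\ref{zeta}). By Minkowski's inequality, replacing the $\zeta_k$ by the
$\zeta_k^*$ in our sum causes a mean square error of at most
$Cn^{-\theta}\E(M-n)^2=Cn^{1-\theta}$.

Given $\Po^*$, the $\zeta_k^*$ are independent and identically distributed.
Their conditional mean has the law of
$\beta:=n^{-1}\int\Delta\,d\nu-\bar\alpha$. Their sum therefore has second
moment at most $\sqrt n\,\E(\zeta_m^*)^2+n\E\beta^2$. By (\ref{varf}) and
Lemma \ref{varlow}, $\E(\zeta_m^*)^2\le\Lambda+v_n/n$. The variables
$\Delta_R(x)$ and $\Delta_R(z)$ are independent when $|x-z|>2R$, so by
(\ref{stab}) and (\ref{varf}) with $R=\sqrt L$,
$$
\E\beta^2\le\Lambda R^{-\theta}+\Lambda R^d/n\le Cn^{-\theta}.
$$
Since $v_n\ge n/\Lambda$, these estimates prove the lemma.
\end{proof}

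The variable $G(\X_n)$ differs from $F(\X_n)$ by a constant, and $F(\X_n)$ has
the law of $nLW_n$. So Lemma \ref{poisclt}, Lemma \ref{depois} and
(\ref{perturb}) give (\ref{rate}), together with
\begin{equation}\label{ratio}
n^{2+2/d}\Var W_n=v_n(1+O(n^{-\theta})).
\end{equation}
By Lemma \ref{varlow} this implies (\ref{lower}), and Theorem \ref{main} is
proved. \qed

\subsection{Proof of Theorem \ref{torus}}

Write $\T_L:=\R^d/L\Z^d$, and attach a subscript $L$ to $F$, $G$ and
$\bar\alpha$ on this torus. Let $m_L:=\E F_L(\Po)$ and
$\sigma_L^2:=L^{-d}\Var G_L(\Po)$. We shall compare $\sigma_L$ with
$\sigma_\ell$ for
$$
L^{1/4}\le\ell\le L^{1/2}.
$$
Let $Q\subset\T_L$ be a cube of side $\ell$. Identifying its opposite faces
turns $\tilde\Po:=\Po\cap Q$ into a Poisson process on $\T_\ell$. Let $f$ and
$\tilde f$ be the potentials of $\Po$ on $\T_L$ and of $\tilde\Po$ on
$\T_\ell$.

By uniqueness, each potential is stationary on its torus, and so has
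expectation zero at every point. By (\ref{varf}) and (\ref{Lq}),
\begin{equation}\label{second}
\E f(y)^2+\E f_{\Po^y}(y)^2\le\Lambda,\qquad
m_L=L^d\,\E f_{\Po^y}(y)\le\Lambda L^d .
\end{equation}
Let $\eta_r$ be the uniform probability density on a centered ball of radius
$r\in[1,\ell/4]$. The Poincar\'e inequality, stationarity and Young's
inequality give
\begin{equation}\label{smooth}
\E(f*\eta_r)(y)^2\le\E\|u_0*\eta_r\|_2^2
\le\E\|u_0\|_q^2\,\|\eta_r\|_{18/17}^2\le\Lambda r^{-d/9}.
\end{equation}
The corresponding bounds hold for $\tilde f$ and $m_\ell$.

\begin{lemm}\label{compare}
We have $\E\int_Q(f-\tilde f)^2\le C\ell^{d-\theta}$.
\end{lemm}

\begin{proof}
{\em Step 1: $f$ is nearly optimal on $\T_\ell$.} For a function $h$ on $Q$,
let $h^\flat(y)$ be $h(y)$ truncated to $[-b(y),b(y)]$, where
$b(y):=\dist(y,\partial Q)$. If $h$ is $1$-Lipschitz then so is $h^\flat$.
Since $h^\flat$ vanishes on $\partial Q$, it is also $1$-Lipschitz on
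$\T_\ell$. Put $J_Q(h):=\sum_{x\in\tilde\Po}h(x)-\int_Qh$. By the Mecke
formula, stationarity and (\ref{second}),
$$
\E J_Q(f)=(\ell/L)^dm_L,\qquad\E J_Q(\tilde f)=m_\ell .
$$
For any random variable $Z$ we have $\int_0^\infty\E(|Z|-s)_+\,ds=\E Z^2/2$.
So by the same three facts, for $h=f$ and for $h=\tilde f$,
\begin{equation}\label{cut}
\E\int_Q|h-h^\flat|+\E|J_Q(h)-J_Q(h^\flat)|\le\Lambda\ell^{d-1}.
\end{equation}

Place $\lfloor L/\ell\rfloor^d$ disjoint cubes of side $\ell$ in $\T_L$. As a
competitor on $\T_L$, take the function equal to the appropriate
$\tilde f^\flat$ on each cube and to zero elsewhere. Since
$\E(\rho_\Po-1)^2=L^{-d}$, we obtain
$$
m_L\ge\lfloor L/\ell\rfloor^d(m_\ell-\Lambda\ell^{d-1})-\Lambda L^{d/2}.
$$
As $\ell/L\le1/\ell$ and $m_\ell\le\Lambda\ell^d$, this gives
$(\ell/L)^dm_L\ge m_\ell-\Lambda\ell^{d-1}$. Now consider on $\T_\ell$ the
deficit
$$
\mathcal D:=F_\ell(\tilde\Po)-J_{\tilde\Po}(f^\flat)\ge0 .
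$$
Since $J_{\tilde\Po}(f^\flat)=J_Q(f^\flat)-(\rho_{\tilde\Po}-1)\int_Qf^\flat$,
it follows from (\ref{second}) and (\ref{cut}) that
\begin{equation}\label{deficit}
\E\mathcal D\le m_\ell-(\ell/L)^dm_L+\Lambda\ell^{d-1}\le\Lambda\ell^{d-1}.
\end{equation}

{\em Step 2: the difference varies slowly.} On $\T_\ell$ put
$U:=f^\flat-\tilde f$. Let $a$ be the restriction of $\tilde f$ to
$\tilde\Po$, and set $U_t:=U\circ\tau_{a+tU}$. Since $f^\flat\ge g_{a+U}$ and
$\tilde f=g_a$, (\ref{slopes}) gives
$$
U\ge\int_0^1U_t\,dt\ge\tfrac12(U_0+U_{1/2})\ge U_0 .
$$
By (\ref{cells}),
$\rho_{\tilde\Po}\int(U-U_0)=-J_{\tilde\Po}(U)=\mathcal D$. Therefore
$\int(U_{1/2}-U_0)\le C\mathcal D$, and $\|U-U_t\|_1\le C\mathcal D$ for all
$t\le1/2$. Apply (\ref{key2}) with $u=U/2$ and $T$ the identity, and average
over $v$ with density $\eta_r$. This gives
$$
\|U-U*\eta_r\|_1\le C\mathcal D+Cr(N\ell^d\mathcal D)^{1/2}.
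$$
By (\ref{deficit}), $\E\|U-U*\eta_r\|_1\le\Lambda r\ell^{d-1/2}$.

{\em Step 3: conclusion.} Take $r=\ell^{1/8}$. On $Q$ put
$$
A:=(f-f*\eta_r)-(\tilde f-\tilde f*\eta_r),
$$
each convolution being taken on its own torus. Then $|A|\le2r$. The two kinds
of convolution agree at distance more than $r$ from $\partial Q$. So Step 2
and (\ref{cut}) give
$$
\E\int_Q|A|\le\Lambda r\ell^{d-1/2}+\Lambda\ell^{d-1}+Cr^2\ell^{d-1}
\le\Lambda\ell^{d-3/8}.
$$
Hence $\E\int_QA^2\le\Lambda\ell^{d-1/4}$. Since
$f-\tilde f=A+f*\eta_r-\tilde f*\eta_r$, the lemma follows from
(\ref{smooth}).
\end{proof}

For $x\in Q$ put $\tilde\Delta(x):=D_xF_\ell(\tilde\Po)$. If $x$ is at
distance more than $r+1$ from $\partial Q$, apply Lemma \ref{local} to the two
tori, noting that $\E(\rho_\Po-\rho_{\tilde\Po})^2\le C\ell^{-d}$. For other
$x$, use (\ref{close}) and (\ref{second}). Taking $r$ to be a small power of
$\ell$, we obtain from Lemma \ref{compare} that
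$$
\int_Q\E(\Delta(x)-\tilde\Delta(x))^2\,dx\le C\ell^{d-\theta}.
$$
By stationarity and Jensen's inequality, also
$|\bar\alpha_L-\bar\alpha_\ell|\le C\ell^{-\theta}$.

Let $H$ be the sum of $G_\ell(\Po\cap Q)$ over $\lfloor L/\ell\rfloor^d$
disjoint cubes $Q$ of side $\ell$. The summands are independent, so
$\Var H=\lfloor L/\ell\rfloor^d\ell^d\sigma_\ell^2$. The uncovered part of
$\T_L$ has volume at most $CL^d/\ell$, and there
$\E(\Delta(x)-\bar\alpha_L)^2\le\Lambda$. The Poincar\'e inequality now gives
$$
\Var(G_L(\Po)-H)\le CL^d\ell^{-\theta}.
$$
The same inequality, with (\ref{varf}), shows that $\sigma_\ell^2\le\Lambda$.
Hence
$$
|\sigma_L-\sigma_\ell|\le C\ell^{-\theta}\qquad\text{whenever }
\ell^2\le L\le\ell^4 .
$$
Summing along the scales $\ell,\ell^2,\ell^4,\ldots$ extends this bound to all
$L\ge\ell^2$. So $\sigma_L$ converges to a finite limit $\sigma$, and
$|\sigma_L-\sigma|\le CL^{-\theta}$. By Lemma \ref{varlow},
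$\sigma_L\ge c(\log L)^{-C}$, which is incompatible with $\sigma=0$. Finally,
$v_n=n\sigma_L^2$, so (\ref{ratio}) completes the proof of Theorem
\ref{torus}. \qed

\end{document}
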